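\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\nv}{\mathsf{v}}
\newcommand{\nE}{\mathsf{e}}
\newcommand{\nt}{\mathsf{t}}
\newcommand{\Edge}{\on{Edge}}
\newcommand{\Ver}{\on{Vert}}
\newcommand{\Tet}{\on{Tet}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Vol}{\on{Vol}}
\newcommand{\Tor}{\on{Tor}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\sign}{\on{sign}}
\newcommand{\im}{\on{im}}

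\begin{document}

\title[Asymptotics of Turaev--Viro invariants]{Spherical tetrahedra and the asymptotics of Turaev--Viro invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $Y$ be a closed, connected, oriented three-manifold and $r\ge 3$ an integer. The Turaev--Viro invariant $TV(Y,r)$ at $q=e^{\pi i/r}$ is a state sum of quantum $6j$ symbols over a triangulation of $Y$. It equals $|Z(Y,r)|^2$, where $Z(Y,r)$ is the Reshetikhin--Turaev invariant \cite{Ro}.

Witten's path integral \cite{Wi,FG} predicts an asymptotic expansion of $Z(Y,r)$ as $r\to\infty$, in terms of the Chern--Simons invariants, torsions and spectral flows of flat $SU(2)$ connections. Expansions of this kind have been established for particular families. These include lens spaces and torus bundles \cite{Je}, finite order mapping tori \cite{AH}, most surgeries on the figure eight knot \cite{CM}, and Seifert fibered homology spheres \cite{AHL}. We know of no earlier result of this kind, for either $Z$ or $TV$, that applies to an arbitrary $Y$.

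Taylor and Woodward \cite{TW} applied stationary phase formally to the state sum and arrived at an integral $I(Y,[\rho])$ over the edge lengths of spherical tetrahedra. Their main theorem is that it is invariant under the Pachner moves if it converges. They left open its convergence for $Y\neq S^3$, its relation to the torsion, the identification of the phase, and every rigorous connection with $TV(Y,r)$.

In this paper we answer these questions. We show that, with a corrected constant, the integral converges whenever $\rho$ lies on a Morse--Bott component of the representation variety, and we evaluate it in terms of Reidemeister torsion (Theorem \ref{value}). We prove that \emph{for every $Y$, the invariant $TV(Y,r)$ has a complete asymptotic expansion} in rational powers of $r$ and powers of $\log r$, whose frequencies are differences of Chern--Simons invariants (Theorem \ref{all}). When the flat $SU(2)$ connections are Morse--Bott, we prove that \emph{the leading terms are exactly those of the norm-square of Witten's formula}, constants and phases included (Theorem \ref{witten}). We do not determine the argument of $Z(Y,r)$, and in the degenerate case we do not exclude logarithms.

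The main difficulty is that the asymptotic formula for the $6j$ symbol fails near degenerate tetrahedra. Rather than estimate those terms, we use skein relations to replace the state sum, up to $O(r^{-\infty})$, by one in which they do not occur (Theorem \ref{gauge}).

Several ingredients have precedents. The gauge symmetry at the vertices which lies behind Theorem \ref{gauge} is familiar for the Ponzano--Regge model \cite{FL}, and Barrett and Naish-Guzman \cite{BN} related that model to torsion. Our observables come from Roberts' chain mail \cite{Ro,BFG}. Curve operators were studied asymptotically in \cite{MP,De}. The complex of edge lengths and defect angles is Korepanov's \cite{Ko}. Formulas for the torsion by Gram determinants were proved for hyperideal tetrahedra by Wong and Yang \cite{WY}, and for ideal ones by Ming and Wu \cite{MW}. The last authors also evaluate infinitesimal isometries at the vertices, as we do in Section \ref{geom}.

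\section{The $6j$ symbol and its complete asymptotic expansion}

Put $h=\pi/r$, $\langle n\rangle=2\sin nh$ and $\langle n\rangle!=\langle1\rangle\cdots\langle n\rangle$. Then $\langle n\rangle!\,\langle r-1-n\rangle!=r$. A \emph{color} is an element $j\in\{0,\frac12,\dots,\frac{r-2}2\}$, and its \emph{length} is $l=h(2j+1)$. A triple of colors is \emph{admissible} if it satisfies the triangle inequalities and its sum is an integer at most $r-2$.

Color the edges of a tetrahedron $0123$ so that the faces are admissible. Let $a_1,\dots,a_4$ be the sums of the colors around the faces, $b_1,b_2,b_3$ the sums around the quadrilaterals, and $b_4=r-2$. By the identity above, Racah's formula for the $6j$ symbol takes the form
\begin{equation}\label{racah}
\{j\}=\frac{\langle1\rangle}{r}\prod_{m,n=1}^4\langle b_m-a_n\rangle!^{1/2}
\sum_{z=\max a_n}^{\min b_n}\frac{(-1)^z}{\prod_{n=1}^4\langle z-a_n\rangle!\,\langle b_n-z\rangle!}.
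\end{equation}

Write $c_{ab}=\cos l_{ab}$ and $c_{aa}=1$. Let $\mT\subset(0,\pi)^6$ be the set where $(c_{ab})$ is positive definite. It parametrizes non-degenerate spherical tetrahedra, and it is convex in the coordinates $c_{ab}$. Let $G=\det(c_{ab})$, and let $G_{abc}$ be the minor belonging to a face. Denote the interior and exterior dihedral angles by $\phi_e$ and $\theta_e=\pi-\phi_e$. By Schl\"afli's formula the function
\[
R=\sum_e l_e\theta_e+2\Vol
\qquad\text{satisfies}\qquad dR=\sum_e\theta_e\,dl_e .
\]

We use the three-term recurrence for the $6j$ symbol, that is, for the $q$-Racah polynomials (see \cite{TW6j,MP}), written in terms of lengths. As a function of $l=l_{01}$, the quantity $U=\sqrt{\sin l}\,\{j\}$ satisfies
\begin{equation}\label{rec}
\mathsf a(l+h)U(l+2h)+\mathsf a(l-h)U(l-2h)-2\mathsf b(l)U(l)=-2c_{23}U(l),
\end{equation}
where
\[
\mathsf a=\frac{\sqrt{G_{012}G_{013}}}{\sin l\,\sqrt{\cos^2h-c_{01}^2}},\qquad
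\mathsf b=\frac{(c_{02}c_{03}+c_{12}c_{13})\cos h-c_{01}(c_{02}c_{13}+c_{12}c_{03})}{\cos^2h-c_{01}^2}.
\]
These are even in $h$. Let $\mathsf a_0,\mathsf b_0$ be their values at $h=0$. Projecting the vertices $2,3$ to the plane of the edge $01$ and to its orthogonal complement gives
\begin{equation}\label{cosine}
c_{23}=\mathsf b_0-\mathsf a_0\cos\theta_{01},\qquad \sqrt G=\mathsf a_0\sin l_{01}\sin\theta_{01}.
\end{equation}

The leading term of the following expansion is due to Taylor and Woodward \cite{TW6j}. We need all orders, with uniform errors.

\begin{theorem}\label{sixj}
There are smooth complex functions $B_k$ on $\mT$, with $B_0=G^{-1/4}$, such that
\[
\{j\}\sim 2\pi r^{-3/2}\on{Re}\Big(e^{iR(l)/2h+i\pi/4}\sum_{k\ge0}h^kB_k(l)\Big)
\]
uniformly for admissible $j$ with lengths in a compact subset of $\mT$.
\end{theorem}

\begin{proof}
We first work near the point $l_*$ at which all lengths are $\pi/2$. We then extend the result by \eqref{rec}, in the manner of Schulten and Gordon \cite{SG}.

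The summand in \eqref{racah} is $r^{-4}(-1)^zP(z)$, where
\[
P(z)=\prod_{n=1}^4\ \prod_{k=1}^{r-1-b_n+a_n}\langle z-a_n+k\rangle .
\]
For $l$ near $l_*$, $P$ vanishes at the residues mod $r$ outside the range of summation. It is real on the real axis, and it is a combination of the $e^{ihmz}$ with $|m|\le3r-2$ and $m\equiv r$ mod $2$. Only $m=\pm r$ survive the summation. So for any $z_0$,
\[
\sum_{z \bmod r}(-1)^zP(z)=2\on{Re}\int_{z_0}^{z_0+r}P(z)e^{i\pi z}dz .
\]

Put $x=h(z+2)$, $\alpha_n=h(a_n+\frac32)$ and $\beta_n=h(b_n+2)$. The $\alpha_n$ and $\beta_1,\beta_2,\beta_3$ are the half-perimeters of the faces and quadrilaterals, and $\beta_4=\pi$. Let $\Lambda(x)=-\int_0^x\log(2\sin t)\,dt$, continued from $(0,\pi)$ to both half-planes. The formulas of Stirling and Euler--Maclaurin give
\[
\langle n\rangle!=\sqrt r\,e^{-\Lambda(hn+h/2)/h}(1+O(h))
\]
for $hn$ in a compact subset of $(0,\pi)$. Applying Euler--Maclaurin also to $\log P$ on the line $\on{Im}x=\frac14\log2$, we obtain
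\[
\{j\}=\frac4r\on{Re}\int e^{f(x,l)/h}\prod_n\big(2\sin(\beta_n-x)\big)^{-1/2}(1+O(h))\,dx,
\]
\[
f=i\pi x+\sum_n\big(\Lambda(x-\alpha_n)+\Lambda(\beta_n-x)\big)-\frac12\sum_{m,n}\Lambda(\beta_m-\alpha_n).
\]
The integral is over $\frac{3\pi}8\le\on{Re}x\le\frac{11\pi}8$. The factor $1+O(h)$ has a complete uniform expansion with analytic coefficients.

At $l_*$ we have $\alpha_n=3\pi/4$ and $\beta_n=\pi$. The derivative of $\on{Re}f$ along the contour has the sign of $\sin(\frac{7\pi}4-2\on{Re}x)$. So $\on{Re}f$ has a unique maximum, at $x_0=\frac{3\pi}4+\zeta$ with $\zeta=\frac\pi8+\frac i4\log2$. Here
\[
\pi-x_0=\bar\zeta,\qquad e^{2i\zeta}=\tfrac{1+i}2,\qquad 2\sin\zeta=2^{-1/4}e^{i\pi/8},\qquad\cot\zeta=2-i .
\]
Thus at $(x_0,l_*)$ we have $\partial_xf=0$, $\partial_x^2f=-16$ and $\partial f/\partial l_e=i\pi/4$, and the amplitude is $\sqrt2e^{i\pi/4}$. Moreover $\on{Im}f=7\pi^2/8=R(l_*)/2$. In terms of the Bloch--Wigner function, $\on{Re}f=4D(\frac{1+i}2)-4D(i)$, which vanishes because $D(\frac1{1-z})=D(z)$. The saddle point method with parameters now gives, for $l$ near $l_*$,
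\[
\{j\}\sim2\pi r^{-3/2}\on{Re}\Big(e^{F(l)/h+i\pi/4}\sum h^kB_k(l)\Big),
\]
with errors measured relative to $|e^{F/h}|$. The functions $F,B_k$ are analytic, and at $l_*$ we have $F=iR/2$, $\partial F/\partial l_e=i\pi/4$, $B_0=1$.

Substitute this into \eqref{rec}. The result has the form $\on{Re}(e^{F/h}C)=O(h^\infty|e^{F/h}|)$ at lattice points, for a formal series $C$ with smooth coefficients. The argument of $e^{F/h}$ changes by about $\pi/2$ between neighboring lattice points, and these points become dense. So $C=0$. By \eqref{cosine}, its first two coefficients give
\[
\cosh\Big(2\frac{\partial F}{\partial l_{01}}\Big)=\cos\theta_{01},\qquad
\frac{\partial}{\partial l_{01}}\big(\sqrt G\,B_0^2\big)=0 .
\]
The same holds for each edge, by symmetry. Hence $F=iR/2$ and $B_0=G^{-1/4}$, which is the theorem near $l_*$.

Suppose the theorem holds near one point of a compact segment in $\mT$ parallel to the $l_{01}$-axis. The equation $C=0$ is a recursive system of linear first order differential equations in $l_{01}$ for the $B_k$. Its leading coefficient is a nonzero multiple of $\mathsf a_0\sin\theta_{01}$, so the $B_k$ extend to a thin box around the segment. The series for $r^{3/2}U$, truncated at order $n$, satisfies \eqref{rec} up to $O(h^n)$. It has the correct value up to $O(h^n)$ at two consecutive points of each lattice line. The transfer matrix of \eqref{rec} is
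\[
\begin{pmatrix}2\cos\theta_{01}&-1\\1&0\end{pmatrix}+O(h).
\]
Its leading part has distinct eigenvalues $e^{\pm i\theta_{01}}$, and so preserves a smoothly varying norm. Products of $O(1/h)$ consecutive transfer matrices, and their inverses, are therefore bounded. Thus the error is $O(h^{n-1})$ throughout the box.

Every point of $\mT$ is joined to $l_*$ by finitely many segments parallel to the axes. The local coefficients agree on overlaps, by the argument which showed that $C=0$.
\end{proof}

\section{The Turaev--Viro invariant with observables}\label{obs}

Fix a simplicial triangulation of $Y$ with $\nv$ vertices, $\nE$ edges and $\nt=\nE-\nv$ tetrahedra. Let $\eta=\sqrt{2/r}\,\sin h$. Then \cite{KL,Ro}
\begin{equation}\label{tv}
TV(Y,r)=\eta^{2\nv}\sum_j\prod_e(-1)^{2j_e}\frac{\sin l_e}{\sin h}\prod_f(-1)^{j(f)}\prod_\tau\{j(\tau)\}.
\end{equation}
The sum is over admissible colorings, and $j(f)$ is the sum of the colors of the triangle $f$. In this normalization $TV(S^3,r)=\eta^2$. Let $\mL$ be the set of labellings $l:\Edge\to(0,\pi)$ with $l(\tau)\in\mT$ for every tetrahedron $\tau$.

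Number the vertices of each tetrahedron $0,1,2,3$, compatibly with the orientation. In the notation of \eqref{rec}, define a modified symbol $\{j\}'$ by
\begin{multline}\label{mod}
\sqrt{\sin l}\,\{j\}'=-2i\,\mathsf a(l+h)\sin(2l+2h)U(l+2h)\\
+2i\,\mathsf a(l-h)\sin(2l-2h)U(l-2h).
\end{multline}
By Theorem \ref{sixj}, $\{j\}$ is a sum of two series with phases $e^{is(R/2h+\pi/4)}$, $s=\pm1$. The same is true of $\{j\}'$. By \eqref{cosine}, its leading coefficients are those of $\{j\}$ multiplied by $s\hat w_\tau$, where
\[
\hat w_\tau(l)=8c_{01}\sqrt{G(l(\tau))}.
\]
For $F\in C_c^\infty(\mL)$, $J\subset\Tet$ and $r$ large, let $TV(F,J)$ be the sum \eqref{tv} with an extra factor $F(l)$, and with $\{j(\tau)\}'$ in place of $\{j(\tau)\}$ for $\tau\in J$.

We express these sums in the skein theory of \cite{BHMV} at $A=-e^{ih/2}$. Remove a small ball around each vertex $v$ of $Y$, and let $D$ be the double of the result along the boundary spheres $S_v$. The doubles $K_e$ of the edges form a link $K\subset D$.

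Let $B=\bigcup B_\tau$ be a regular neighborhood of the dual $1$-skeleton, written as a union of balls meeting in discs. The punctured manifold is $B$ with a $2$-handle attached along a curve $\Gamma_e\subset\partial B$ for each edge. Hence $D$ is obtained from the double of $B$ by surgery on the $\Gamma_e$, with the surface framing. We frame $K_e$ as a $0$-framed meridian of $\Gamma_e$.

Cut the double of $B$ along the doubled discs, and cap each hole by a ball containing a trivalent vertex. For each $\tau$ this gives a three-sphere with a tetrahedral graph on its equator. The four regions of the equator correspond to the vertices of $\tau$.

Take the disc in $B_\tau$ whose boundary runs through the regions $0,2,1,3$. Its double is a sphere punctured four times by the graph. Let $\gamma_{01},\gamma_{23}$ be the doubles of the chords joining $0$ to $1$ and $2$ to $3$. They are meridians of the two edges of the graph which miss this sphere. Let $\gamma_\pm$ be the images of $\gamma_{23}$ under the two Dehn twists along $\gamma_{01}$, with the surface framing. Define skein elements
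\[
w_\tau=\gamma_--\gamma_+,\qquad w_J=\bigcup_{\tau\in J}w_\tau .
\]
Finally, choose a polynomial in the $-2\cos l_e$ which agrees with $F$ at the lengths of all colorings. Let $F(K)$ be the corresponding cable of $K$.

\begin{proposition}\label{chain}
With a suitable choice of which twist is called positive,
\[
TV(F,J)=\eta^{\nv}Z(D;F(K)\cup w_J),\qquad TV(Y,r)=\eta^\nv Z(D).
\]
Here a framing factor of modulus one, independent of $F$ and $J$, has been absorbed into $Z(D;\cdot)$.
\end{proposition}

\begin{proof}
This is the computation of \cite{Ro,BFG} with extra curves. In the surgery formula $\Gamma_e$ carries the $2j_e$-th Jones--Wenzl idempotent, with weight $\eta(-1)^{2j_e}\sin l_e/\sin h$. A meridian multiplies this term by $-2\cos l_e$, so $F(K)$ contributes $F(l)$.

Each cut imposes admissibility and contributes $(\eta\vartheta_f)^{-1}$, where the theta network $\vartheta_f$ has sign $(-1)^{j(f)}$. Each three-sphere contributes $\eta$ times the tetrahedral network, whose value is $\{j(\tau)\}\prod_{f\subset\tau}|\vartheta_f|^{1/2}$ \cite{KL}. The total power of $\eta$ is $\nE-2\nt+\nt=\nv$. This proves the formulas without $w_J$.

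The tetrahedral network pairs the two standard bases of the space of the four-punctured sphere. The curve $\gamma_{23}$ acts on the second basis by $-2c_{23}$. As the pairing is non-degenerate, \eqref{rec} gives the matrix of $\gamma_{23}$ in the first basis, suitably scaled. A twist along $\gamma_{01}$ is diagonal in that basis, and the ratio of its eigenvalues at $l+2h$ and at $l$ is $e^{\pm2i(l+h)}$. Conjugating the matrix by the two twists and subtracting gives \eqref{mod}.
\end{proof}

\section{Spherical tetrahedra and twisted homology}\label{geom}

\subsection{Flat labellings}

For $l\in\mL$ and $s:\Tet\to\{\pm1\}$ define
\[
\omega_e=2\pi-\sum_{\tau\supset e}s(\tau)\phi_{e,\tau},\qquad
S_s=\sum_el_e\omega_e+2\sum_\tau s(\tau)\Vol(\tau).
\]
By Schl\"afli's formula $\partial S_s/\partial l_e=\omega_e$. So $H=(\partial\omega_e/\partial l_{e'})$ is the Hessian of $S_s$. The pair $(l,s)$ is \emph{flat} if every $\omega_e$ lies in $2\pi\Z$.

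A \emph{configuration} $(\rho,p)$ consists of a representation $\rho:\pi_1(Y)\to SO(4)$ and an equivariant map $p$ from the vertices of the universal cover to $S^3\subset\R^4$. We require the four vectors of each tetrahedron to be independent. For each $\rho$ this holds for almost all $p\in(S^3)^\nv$, because the triangulation is simplicial.

A configuration has edge lengths $l$ and signs $s(\tau)=\on{sgn}\det(p_0,p_1,p_2,p_3)$, and these form a flat pair. Conversely, the tetrahedra of a flat pair can be developed into $S^3$, uniquely up to $SO(4)$, and there is no holonomy around the edges. Thus flat pairs correspond bijectively to configurations modulo $SO(4)$, as in \cite{TW}.

\subsection{The torsion}

Let $\g$ be $\mathfrak{so}(4)=\bigwedge^2\R^4$ with the $e_a\wedge e_b$ orthonormal, or $\mathfrak{su}(2)$ with the inner product $-\tr(\xi\xi')$. The splitting $\mathfrak{so}(4)=\mathfrak{su}(2)^2$ is then an isometry. Regard $\g$ as a local system through $\Ad\rho$, and write $H^k=H^k(Y;\g)$, $h^k=\dim H^k$.

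Choose Lebesgue measures $m_0$ on $H^0\cong H_3$ and $m_1$ on $H^1\cong H_2$. Give $H_0=(H^0)^*$ and $H_1=(H^1)^*$ the dual measures. Choose any measures on the spaces of boundaries $\mathcal B_k$. The chain group $C_k(Y;\g)$ has a filtration with quotients $\mathcal B_k,H_k,\mathcal B_{k-1}$. Let $t_k$ be the ratio of the resulting product measure to the Euclidean one. The Reidemeister torsion is
\[
\Tor(\rho)=\frac{t_1t_3}{t_0t_2}.
\]
It is independent of the triangulation \cite{Mi}, and $\sqrt{\Tor(\rho)}\,m_1/m_0$ is independent of $m_0,m_1$.

Now fix a configuration and take $\g=\mathfrak{so}(4)$. Put $P=\bigoplus_vT_{p_v}S^3$ and $L=\R^{\Edge}$, and let $\delta:P\to L$ be the differential of the edge lengths. For an oriented edge $e$, let $u_e\in\g$ be the unit bivector generating translation along $e$. Define
\[
\on{ev}:C^0(Y;\g)\to P,\quad \xi\mapsto(\xi_vp_v),\qquad
\ell:C^1(Y;\g)\to L,\quad z\mapsto(\langle z_e,u_e\rangle).
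\]
Then $\ell\circ d=\delta\circ\on{ev}$. The vector $\ell(z)$ is the change of the lengths when the connection is varied by $z$ and $p$ is held fixed. Put
\[
W=\prod_\tau G(l(\tau))^{-1/4}\prod_e\sin l_e,
\]
and let $\det'$ denote the product of the nonzero singular values.

\begin{theorem}\label{torsion}
The maps $\on{ev}$ and $\ell$ induce isomorphisms $H^0\cong\ker\delta$ and $H^1\cong\ker H/\im\delta$. If $m_0,m_1$ correspond to the Euclidean measures on these spaces, then
\[
\Tor(\rho)=W^2\,\frac{(\det'\delta)^2}{\det'H}.
\]
\end{theorem}

The proof uses two lemmas. For a simplex $\sigma$, let $\kk_\sigma\subset\g$ be the subalgebra fixing its vertices, and put $Q_\sigma=\g/\kk_\sigma$. The dimension of $\kk_\sigma$ is $3$ for a vertex, $1$ for an edge, and $0$ otherwise. Define $P_\sigma,L_\sigma$ using the vertices and edges of $\sigma$. Each of these systems has maps from a simplex to its faces, and so defines a chain complex $C(\kk),C(Q),C(P),C(L)$.

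\begin{lemma}\label{jac}
For $k=\dim\sigma\le3$ the sequence $0\to Q_\sigma\to P_\sigma\to L_\sigma\to0$ is exact. The Euclidean measures satisfy $dp=J_\sigma\,d\xi\,dl$, where
\[
J_\sigma=G_\sigma^{(2-k)/2}\prod_{e\subset\sigma}\sin l_e
\]
and $G_\sigma$ is the Gram determinant of $\sigma$.
\end{lemma}

\begin{proof}
Write $k+1$ independent vectors in $\R^4$ as $x=Ot$, with $O$ an orthonormal frame and $t$ upper triangular. Let $c=t^Tt$ be their Gram matrix. Then $(O,c)$ are coordinates, which gives exactness. The Jacobians are
\[
dx=\prod_{a=0}^kt_{aa}^{3-a}\,dt\,dO,\qquad dc=2^{k+1}\prod_{a=0}^kt_{aa}^{k+1-a}\,dt .
\]
So $dx=2^{-k-1}G_\sigma^{(2-k)/2}dc\,dO$. At unit vectors $dx_a=\frac12dc_{aa}\,dp_a$, and $|dc_{ab}|=\sin l_{ab}\,dl_{ab}$.
\end{proof}

The complex $C(P)$ is the sum over $v$ of $T_{p_v}S^3$ tensored with the complex of simplices containing $v$. The integral homology of the latter is $\Z$, in degree $3$. So $C(P)$ has homology $P$, in degree $3$, and torsion $1$. Likewise $C(L)$ has homology $L$ and torsion $1$. By Lemma \ref{jac}, the only homology of $C(Q)$ is
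\begin{equation}\label{HQ}
H_3(Q)=\ker\delta,\qquad H_2(Q)=L/\im\delta .
\end{equation}
Explicitly, given $y\in L$, choose velocities $x_\tau\in P_\tau$ inducing $y$ on the edges of $\tau$. The corresponding class is that of
\[
\xi(y)=\partial\sum_\tau x_\tau\,\tau\ \in C_2(Q)=C_2(Y;\g).
\]

Let $\iota:P\to C_0(Y;\g)$ and $\iota:L\to C_1(Y;\g)$ be the adjoints of $\on{ev}$ and $\ell$ for the invariant form $\langle\xi,*\xi'\rangle$, where $*$ is the Hodge star. Since $\kk_v^\perp=*\kk_v$ and $\kk_e=\R\,{*u_e}$, they are isometries onto $C_0(\kk)$ and $C_1(\kk)$. They identify $C(\kk)$ with $\delta^T:L\to P$.

\begin{lemma}\label{bdry}
We have $\partial\xi(y)=\pm\iota(Hy)$ in $C_1(Y;\g)$, with a sign depending only on conventions.
\end{lemma}

\begin{proof}
Changing an $x_\tau$ by a rigid motion changes $\xi(y)$ by a boundary. So, to find the coefficient of an edge $e$, we may assume that each $x_\tau$ with $\tau\supset e$ fixes the first vertex of $e$ and moves the second along $e$.

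Let $\tau_1,\dots,\tau_n$ be these tetrahedra in cyclic order. Under $x_{\tau_k}$ the two faces of $\tau_k$ at $e$ turn about $e$ with angular velocities $a_k^-,a_k^+$. These satisfy $a_k^+-a_k^-=s(\tau_k)\dot\phi_{e,\tau_k}$. The coefficient of $\xi(y)$ on $\tau_k\cap\tau_{k+1}$ is the rotation $\pm(a_{k+1}^--a_k^+)\,{*u_e}$. The sum of these coefficients is $\pm\dot\omega_e\,{*u_e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Consider $0\to C(\kk)\to C(Y;\g)\to C(Q)\to0$. By \eqref{HQ} and Lemma \ref{bdry}, its homology sequence gives $H_3=\ker\delta$, $H_0=\on{coker}\delta^T$, and
\begin{equation}\label{les}
0\to H_2\to L/\im\delta\xrightarrow{\ \pm H\ }\ker\delta^T\to H_1\to0 .
\end{equation}

The maps $\on{ev},\ell$ send the sequence $0\to\g\to C^0(\sigma;\g)\to Z^1(\sigma;\g)\to0$ to that of Lemma \ref{jac}. A cocycle $z$ defines the cycle $\sum_\tau z|_\tau\,\tau$ with coefficients in $Z^1$. Order the vertices, and on each simplex take the primitive of $z$ which vanishes at the last vertex. This shows that the connecting map sends the cycle to $\pm z\cap[Y]$. By naturality, $H^1\cong H_2\to L/\im\delta$ is $\pm\ell$. Likewise $H^0\cong H_3\to\ker\delta$ is $\on{ev}$. This proves the first claim.

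Since $\iota$ is adjoint to $\on{ev}$ and $\ell$, the Euclidean measures on $H_0,H_1$ are dual to $m_0,m_1$. The star makes no difference here, being an involution of the local system.

Multiply the measures on $\g$ and $Q_\sigma$ at each simplex by $J_\sigma$. Both of our short exact sequences of complexes then respect measures, so the multiplicativity of torsion \cite[Theorem 3.2]{Mi} applies. The complexes $C(Q)$ and $C(\kk)$ each have torsion $\det'\delta$, and \eqref{les} contributes $(\det'H)^{-1}$. On the other hand, the rescaling divides $\Tor(\rho)$ by
\[
\prod_\tau J_\tau\prod_fJ_f^{-1}\prod_eJ_e=W^2 .
\]
In the last equality we used that an edge lies in equally many triangles and tetrahedra.
\end{proof}

\section{The semiclassical three-manifold invariant}

\subsection{Definition of the invariant}

Let $\mathsf G$ be $SU(2)$ or $SO(4)$. A connected component $M$ of $\Hom(\pi_1(Y),\mathsf G)$ is \emph{Morse--Bott} if it is a manifold whose tangent space at each point is the space $Z^1$ of group cocycles. For example, the conjugacy class of $\rho$ is such a component if $H^1=0$.

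Give $\g$ the measure coming from the Haar probability measure of $\mathsf G$. The sequence $0\to H^0\to\g\to Z^1\to H^1\to0$ then turns $\sqrt{\Tor}\,m_1/m_0$ into a density $\mu$ on $M$.

For $\mathsf G=SO(4)$, let $\mL_{\flat,M,s}$ be the set of $l$ such that $(l,s)$ is flat with holonomy in $M$. Choose locally a set $\cC$ of $\on{rank}H$ edges with $H_{\cC\cC}$ invertible, and define
\begin{equation}\label{I}
I(Y,M)=(2\pi^2)^{-\nv}\sum_s\int_{\mL_{\flat,M,s}}\nu,\qquad
\nu=W\,\frac{\big|\bigwedge_{e\notin\cC}dl_e\big|}{|\det H_{\cC\cC}|^{1/2}} .
\end{equation}
For a single conjugacy class this is the integral $I(Y,[\rho])$ of \cite{TW}, with two corrections. First, $H$ need not be semidefinite, so we require $H_{\cC\cC}$ to be invertible rather than positive. Second, the constant $2\pi$ used there must be $2\pi^2$. In the computation of the $1$-$4$ move, the integral $(\sin l_a)^{-1}\iint\sin l_b\sin l_c\,dl_b\,dl_c$ over spherical triangles equals $\pi$ rather than $2$, and three distances leave two positions for the new vertex.

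\subsection{Convergence and evaluation}

\begin{theorem}\label{value}
For every Morse--Bott component $M$ and every simplicial triangulation, \eqref{I} converges and $I(Y,M)=\mu(M)$. In particular it is a topological invariant. If $H^1(Y;\Ad\rho)=0$, then
\[
I(Y,[\rho])=\frac{\sqrt{\Tor(\rho)}}{\Vol(SO(4)_\rho)},
\]
where the volume of the centralizer is computed with $m_0$.
\end{theorem}

\begin{proof}
The configurations with $\rho\in M$ form an open set of full measure in $M\times(S^3)^\nv$, on which $SO(4)$ acts freely. The tangent space of the quotient is an extension of $H^1$ by $P/H^0$. By Theorem \ref{torsion}, the differential of $l$ maps it isomorphically onto $\ker H$. Since developing is continuous, the quotient is diffeomorphic to $\bigsqcup_s\mL_{\flat,M,s}$. Each $\mL_{\flat,M,s}$ is thus a submanifold of $\mL$ with tangent space $\ker H$.

The density $\nu/W$ is the quotient of $dl$ by the measure which the form $H$ defines on $L/\ker H$. So it is independent of $\cC$, and is $(\det'H)^{-1/2}$ times the Euclidean measure on $\ker H$. The latter is $\det'\delta\cdot dp\,m_1/m_0$. By Theorem \ref{torsion}, $\nu=\sqrt{\Tor}\,dp\,m_1/m_0$. In other words,
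\begin{equation}\label{push}
\nu\ \text{ is the push-forward of }\ \mu\times dp .
\end{equation}
Every $\rho\in M$ belongs to a configuration, so this pointwise identity also shows that $\mu$ is smooth. The theorem follows because $M$ is compact and $\Vol(S^3)=2\pi^2$.
\end{proof}

For example, $I(S^3)=1/\Vol(SO(4))=1/(16\pi^4)$.

\section{Removing the degenerate tetrahedra}

Let $\mL'\subset\mL$ be the set where no length equals $\pi/2$, so that no $\hat w_\tau$ vanishes on $\mL'$. Call $\rho$ \emph{liftable} if it lifts to $Spin(4)=SU(2)^2$. Choose $\chi\in C_c^\infty(\mL')$, $\chi\ge0$, such that
\[
\bar\chi(\rho):=(2\pi^2)^{-\nv}\int\chi(l(\rho,p))\,dp>0
\]
for every liftable $\rho$. This is possible because for each $\rho$ a generic $p$ has lengths in $\mL'$, and the space of representations is compact.

\begin{theorem}\label{gauge}
There are smooth functions $F_{J,k}$ supported in $\on{supp}\chi$, and a constant $n_0$, such that for every $n$
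\[
TV(Y,r)=\sum_{k<n}h^k\sum_{J\subset\Tet}TV(F_{J,k},J)+O(r^{n_0-n}).
\]
At each flat pair $(l,s)$ with liftable holonomy $\rho$,
\begin{equation}\label{lead}
\sum_JF_{J,0}(l)\prod_{\tau\in J}s(\tau)\hat w_\tau(l)=\frac{\chi(l)}{\bar\chi(\rho)} .
\end{equation}
\end{theorem}

The signs $s$ refer to an orientation of $\R^4$ which is fixed in Lemma \ref{wcl}. We prove the theorem after four lemmas.

\subsection{A handlebody}

In each sphere $S_v$ choose a tree joining the points of $K\cap S_v$. Let $N\subset D$ be a mirror-symmetric regular neighborhood of the union of $K$ and these trees. Its exterior $N'$ consists of two copies of $B$ joined along $\nv$ discs, so $N$ and $N'$ are both handlebodies.

The framed link $K$ is isotopic in $N$ to a system of disjoint curves on $\partial N$. By general position, any link in $D\setminus K$ can be moved within $D\setminus K$ into a collar of $\partial N$ in $N'$. We do this for the links making up each $w_J$.

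The handlebody $N$ has a spine made of two copies of the $1$-skeleton of $Y$, joined by one \emph{connecting edge} through each $S_v$. The $SU(2)$ connections on this spine form the manifold
\[
\mP=\{(g,p)\}=(SU(2)^2)^{\Edge}\times(S^3)^{\Ver}.
\]
We identify $S^3=SU(2)$ with the unit quaternions, on which $g_e=(g_e^+,g_e^-)$ acts by $p\mapsto g_e^+p(g_e^-)^{-1}$. For $e=vv'$, the holonomy of $K_e$ has trace $2\langle p_v,g_ep_{v'}\rangle$. We write this as $2\cos l_e$, which defines $l$ on all of $\mP$. When $g$ is flat and $l\in\mL$, the point $(g,p)$ determines a liftable configuration with lengths $l$.

Let $\mS$ be the space of smooth gauge invariant complex functions on $\mP$, and let $\Pi:\mS\to\mS$ be the average over $p$. Let $\mI\subset C^\infty(\mP)$ be the ideal generated by the entries of $\on{hol}_f^\pm-1$, where $\on{hol}_f^\pm$ is the holonomy of $g^\pm$ around the triangle $f$. The boundaries of the triangles normally generate the kernel of $\pi_1(N)\to\pi_1(D)$. So loops which are homotopic in $D$ have traces congruent mod $\mI$. Averaging over $p$ preserves $\mI$, since the generators do not involve $p$.

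The group $Z^1(Y;\pm1)$ acts on $\mP$ by changing the signs of $g_e^+$ and $g_e^-$ together. We call invariant functions \emph{even}. The action multiplies the trace of a loop by the value of the cocycle on the image of that loop in $Y$. In particular the traces of $K_e$ and $\gamma_\pm$ are even.

Expand the spine to a trivalent graph. By the Peter--Weyl theorem, the normalized spin networks $\varphi_c$ form an orthonormal basis of the $L^2$ closure $\mathcal H$ of $\mS$. Here $c$ runs over the classically admissible colorings. Since the $\varphi_c$ are eigenfunctions of a Laplacian with eigenvalues comparable to $|c|^2$, the space $\mS$ consists of the vectors with rapidly decreasing coefficients. The operator $\Pi$ is the projection onto the colorings which vanish on the connecting edges.

The space $V_r(\partial N)$ of \cite{BHMV} has an orthogonal basis indexed by the colorings admissible at level $r$. Scale its inner product so that the empty link has norm $1$. The colored spine becomes a unit vector when multiplied by $\prod|\Delta|^{1/2}\prod|\vartheta|^{-1/2}$, where the $\Delta$ are the loop values of its edges and the $\vartheta$ the theta values of its vertices. At $A=-1$, where a knot is identified with minus its trace \cite{Bu}, the same expression gives $\varphi_c$; we use this to fix the sign of $\varphi_c$.

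In this way we regard $V_r(\partial N)$ as a subspace of $\mathcal H$, with the empty link equal to $1$. A framed link $\gamma$ in the collar defines an operator $T_\gamma$ on this subspace, and $\Psi_r(u)=\eta^\nv Z(D;u)$ is a linear functional on it. Extend both by zero on the orthogonal complement. They have the following properties.
\begin{enumerate}
\item[(a)] $\|\Psi_r\|=O(r^{n_0})$ for some $n_0$. Indeed $\Psi_r$ is $\eta^\nv$ times the pairing with the vector of $N'$. Before rescaling, the vector of a handlebody of genus $n$ has squared norm $\eta^{1-n}$.
\item[(b)] $\Psi_r\Pi=\Psi_r$. A colored graph meeting the sphere $S_v$ in one point has invariant zero, unless the color at that point is $0$.
\item[(c)] $\Psi_rT_\gamma=\Psi_rT_{\gamma'}$ if $\gamma$ and $\gamma'$ are isotopic in $N'$.
\item[(d)] $\Psi_r(1)=TV(Y,r)$ and $\Psi_r(T_{w_J}F(K))=TV(F,J)$, by Proposition \ref{chain}.
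\end{enumerate}

\subsection{Expansion of curve operators}

For vectors $u(r)\in\mathcal H$, write $u(r)\sim\sum h^ku_k$ if every $u_k$ lies in $\mS$ and $\|u(r)-\sum_{k<n}h^ku_k\|=O(h^n)$ for all $n$.

\begin{lemma}\label{expand}
If $u(r)$ has such an expansion, then so does $T_\gamma u(r)$. Its leading term is $u_0\prod(-\tr\gamma_a)$, the product being over the components of $\gamma$. For $F\in C_c^\infty(\mL)$, the vector $F(K)$ has such an expansion, with leading term $F(l)$.
\end{lemma}

\begin{proof}
The skein relations reduce $T_\gamma$ to products of operators of simple closed curves on $\partial N$. These are self-adjoint, with eigenvalues of the form $-2\cos nh$. So $\|T_\gamma\|$ is bounded in $r$.

Fuse such a curve into the spine by the recoupling rules for a single strand \cite{KL}, as in \cite{MP,De}. The number of moves is independent of the coloring $c$. So $T_\gamma\varphi_c$ involves only $\varphi_{c'}$ with $|c-c'|$ bounded. When $h(1+|c|)$ is small, each coefficient is a sum of boundedly many terms
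\[
\pm A^{k_0}\prod_a\Big(\frac{\sin k_ah}{\sin h}\Big)^{\pm1/2},
\]
with boundedly many factors and with integers $k_a=O(1+|c|)$ independent of $r$.

These terms are holomorphic in a disc $|h|<2\varepsilon/(1+|c|)$, and are bounded there by a polynomial in $|c|$. By Cauchy's estimates, their Taylor coefficients grow polynomially in $|c|$. For $h(1+|c|)\le\varepsilon$, the remainder of order $n$ is at most $h^n$ times a polynomial in $|c|$. For the other $c$ the same bound on the remainder holds trivially, because $T_\gamma$ is bounded and $h(1+|c|)/\varepsilon>1$. Thus there are continuous operators $T^{(k)}_\gamma$ on $\mS$ with
\begin{equation}\label{taylor}
\Big\|T_\gamma u-\sum_{k<n}h^kT_\gamma^{(k)}u\Big\|\le h^n\|u\|_{(n)}
\end{equation}
for continuous seminorms $\|\cdot\|_{(n)}$ on $\mS$. At $h=0$ the recoupling rules are those for $A=-1$, so $T_\gamma^{(0)}$ is multiplication by $\prod(-\tr\gamma_a)$. Together with the bound on $\|T_\gamma\|$, this proves the first claim.

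Write $F(l)=\tilde F(-2\cos l)$ with $\tilde F$ smooth and compactly supported. The operators $T=(T_{K_e})$ are self-adjoint and commute, and
\[
F(K)=\tilde F(T)1=\int\hat F(t)\,e^{it\cdot T}1\,dt
\]
for a Schwartz function $\hat F$. For $0\le x\le1$, define $u_k(x,t)\in\mS$ recursively by
\[
\partial_xu_k=i\sum_{a\le k}t\cdot T^{(a)}u_{k-a},\qquad u_k(0,t)=\delta_{k0}.
\]
The $T^{(0)}$ are multiplications by real smooth functions. So, by variation of constants, every seminorm of $u_k$ grows polynomially in $t$. By \eqref{taylor}, Duhamel's formula and the unitarity of $e^{ixt\cdot T}$, the norm of $e^{it\cdot T}1-\sum_{k<n}h^ku_k(1,t)$ is at most $h^n$ times a polynomial in $|t|$. Integrating against $\hat F$ proves the second claim.
\end{proof}

The recoupling rules preserve homology classes mod $2$. So $T_\gamma$ shifts the characters of $Z^1(Y;\pm1)$ in the same way as $T^{(0)}_\gamma$. In particular $T_{w_J}F(K)$ is even, and so are all its coefficients.

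\subsection{Functions modulo the flatness relations}

Membership in $\mI$ is a local condition, because $\mI$ is finitely generated. It holds automatically near a point at which $g$ is not flat. Put $w_\tau^0=\tr\gamma_+-\tr\gamma_-$ and $w_J^0=\prod_{\tau\in J}w_\tau^0$. These functions are well defined mod $\mI$.

\begin{lemma}\label{wcl}
For one of the two orientations of $\R^4$ the following holds. Near every flat point of $\mP$ with $l\in\mL$ and signs $s$, we have $w_\tau^0\equiv s(\tau)\hat w_\tau(l)$ mod $\mI$ for all $\tau$.
\end{lemma}

\begin{proof}
In the four-punctured sphere, let $x_b$ be the double of a chord from a base point in the region $0$ to the region $b$. It is homotopic in $D$ to the based loop $K_{0b}$. We have $\gamma_{01}=x_1$ and $\gamma_{23}=x_2^{-1}x_3$, and $x_2,x_3$ lie on opposite sides of $\gamma_{01}$. So the two twisted curves are $x_2^{-1}x_1^{\pm1}x_3x_1^{\mp1}$.

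Suppose that $g$ is flat on $\tau$. Choose a gauge in which $g=1$ on $\tau$ and $p_0=1$, so that $x_b$ has holonomy $p_b$. Conjugation by $p_1$ fixes the plane of $p_0,p_1$ and rotates its complement by $2l_{01}$. Hence
\[
2\langle p_2,\ p_1p_3p_1^{-1}-p_1^{-1}p_3p_1\rangle=\pm8c_{01}\det(p_0,p_1,p_2,p_3).
\]
Thus $w^0_\tau=\pm s(\tau)\hat w_\tau$ at such points. The construction of $w_\tau$ depends only on the oriented numbering of $\tau$, so the sign is the same for all tetrahedra. We orient $\R^4$ so that it is $+$.

The connections flat on $\tau$ are cut out by the holonomies of the three faces at the vertex $0$. These are part of a coordinate system on $\mP$. By Hadamard's lemma, a function vanishing on this submanifold lies in $\mI$.
\end{proof}

\begin{lemma}\label{lengths}
For every even $u\in\mS$ there are smooth functions $F_J$ supported in $\on{supp}\chi$ such that $\chi(l)u\equiv\sum_JF_J(l)w_J^0$ mod $\mI$.
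\end{lemma}

\begin{proof}
Fix $l_0\in\mL'$. For each $s$, the flat points of $\mP$ with data $(l_0,s)$ form at most one orbit $O_s$ of the gauge group and $Z^1(Y;\pm1)$. Indeed, they determine the same configuration modulo $SO(4)$, and two flat lifts of an $SO(4)$ connection differ by a cocycle.

At $x\in O_s$, the kernel of the differential of $(l,\on{hol})$ is tangent to the gauge orbit. To see this, take a vector in the kernel and use the gauge group to make its $p$-component zero. It is then a cocycle $z$ with $\ell(z)=0$. By Theorem \ref{torsion}, $z=d\xi$, and after changing $\xi$ by an element of $H^0$ we have $\on{ev}\xi=0$.

So $(l,\on{hol})$ embeds a small transversal to the gauge orbit at $x$. On this transversal $u$ is a smooth function of $(l,\on{hol})$. By Hadamard's lemma, $u\equiv f_s(l)$ there, for a smooth function $f_s$. Since $u$, $l$ and $\mI$ are invariant, the congruence holds near all of $O_s$. Put $f_s=0$ if $O_s$ is empty. By Lemma \ref{wcl},
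\[
u\equiv\sum_sf_s(l)\prod_\tau\frac12\Big(1+s(\tau)\frac{w_\tau^0}{\hat w_\tau(l)}\Big)
\]
near every point of $l^{-1}(l_0)$. As $\mP$ is compact, this holds over a neighborhood of $l_0$. Expand the product, patch by a partition of unity in $l$, and multiply by $\chi$.
\end{proof}

\begin{lemma}\label{relations}
Every even $u\in\mS\cap\mI$ is a finite sum $\sum_a(\tr\gamma_a'-\tr\gamma_a)u_a$. Here $\gamma_a,\gamma_a'$ are framed knots in the collar which are isotopic in $N'$, and $u_a\in\mS$ transforms under $Z^1(Y;\pm1)$ like $\tr\gamma_a$.
\end{lemma}

\begin{proof}
Fix the gauge along a maximal tree. Then $u$ becomes a conjugation invariant function on some $SU(2)^n\subset\mathbb H^n$. We may treat its real and imaginary parts separately. Write $u=\sum_b\tr(X_b(R_b-1))$, where the $R_b$ are the holonomies of the triangles and the $X_b$ are smooth maps to $\mathbb H$. Extend the $X_b$ to $\mathbb H^n$, and average to make them equivariant.

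By Po\'enaru's theorem \cite{Po}, a smooth equivariant map between representations of a compact group is a finite sum of polynomial equivariant maps times smooth invariant functions. By the first fundamental theorem for $SO(3)$, the polynomial equivariant maps $\mathbb H^n\to\mathbb H$ are generated over the invariants by words in the coordinates. So $u$ is a combination of functions $\tr(xR_b)-\tr x$, with $x\in\pi_1(N)$ and coefficients in $\mS$.

The loops $x$ and $xR_b$ differ by conjugates of meridians of $N'$. So they are represented by framed knots in the collar related by slides over meridian discs, and such slides are isotopies in $N'$. Finally, average the identity over $Z^1(Y;\pm1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauge}]
Let $u\in\Pi\mS$ be even. The even function $\bar\chi=\Pi(\chi(l))$ is positive wherever $g$ is flat. So there is an even $u'\in\Pi\mS$ with $\bar\chi u'=u$ near the flat locus. Apply Lemma \ref{lengths} to $u'$ and average over $p$. This gives $u\equiv\Pi\sum_JF_J(l)w_J^0$ mod $\mI$. By Lemma \ref{relations},
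\[
u=\Pi\sum_JT^{(0)}_{w_J}F_J(l)+\sum_a(\tr\gamma_a'-\tr\gamma_a)u_a .
\]
The last sum is fixed by $\Pi$, since the other two terms are. Define
\[
\mathcal Q(u)=\Pi\Big(\sum_JT_{w_J}F_J(K)+\sum_a(T_{\gamma_a}-T_{\gamma_a'})u_a\Big).
\]
By Lemma \ref{expand}, $\mathcal Q(u)$ has an expansion with leading term $u$. All its coefficients are even and lie in $\Pi\mS$. By (b), (c) and (d),
\[
\Psi_r(\mathcal Q(u))=\sum_JTV(F_J,J).
\]

Put $u^{(0)}=1$. Inductively, let $u^{(n)}$ be the coefficient of $h^n$ in $1-\sum_{k<n}h^k\mathcal Q(u^{(k)})$. Then
\[
\Big\|1-\sum_{k<n}h^k\mathcal Q(u^{(k)})\Big\|=O(h^n)
\]
for every $n$. Apply $\Psi_r$ and use (a). For $u=1$ we have $u'=1/\bar\chi$ on the flat locus, which gives \eqref{lead}.
\end{proof}

\section{The semiclassical limit of Turaev--Viro}

For $\alpha:\pi_1(Y)\to SU(2)$, let $CS(\alpha)\in\R/\Z$ be the Chern--Simons invariant. It takes finitely many values.

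\begin{theorem}\label{all}
For every closed, connected, oriented three-manifold $Y$ there are a rational number $a$ and positive integers $n,b_0$ such that
\[
TV(Y,r)\sim\sum_{\gamma}e^{2\pi ir\gamma}\sum_{k\ge0}\sum_{b=0}^{b_0}c_{\gamma,k,b}\,r^{a-k/n}(\log r)^b .
\]
Here $\gamma$ runs over the differences $CS(\alpha)-CS(\alpha')$.
\end{theorem}

Let $\varrho(\alpha)$ be the Atiyah--Patodi--Singer rho invariant of $\Ad\alpha$. We use two consequences of their index theorem \cite{APS}. First, $\varrho\equiv\pm16\,CS$ mod $\Z$, and we fix the sign of $\varrho$ so that this sign is $+$. Second, if $\alpha$ extends over a compact oriented four-manifold $X$ with boundary $Y$, then
\begin{equation}\label{aps}
\varrho(\alpha)=\pm\big(3\sign X-\sign(X;\Ad\alpha)\big)
\end{equation}
with a universal sign. Put
\[
\kappa(\alpha)=\varrho(\alpha)-16\,CS(\alpha)\in\Z/8 .
\]
Up to sign and the usual corrections for kernels, $\kappa$ is twice the spectral flow from the trivial connection. Witten's prediction \cite{Wi,FG,Je} for the contribution of a Morse--Bott component $M\subset\Hom(\pi_1(Y),SU(2))$ is
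\[
Z_M(r)=\Big(\frac r{4\pi^2}\Big)^{(h^1-h^0)/2}\mu(M)\;e^{2\pi ir\,CS(M)}\,e^{i\pi\kappa(M)/4}.
\]
Here $h^1-h^0=\dim M-3$. For an irreducible $\alpha$ with $H^1=0$, the modulus of this term is $\frac12\sqrt{\Tor(\alpha)}$.

\begin{theorem}\label{witten}
Suppose that every component of $\Hom(\pi_1(Y),SU(2))$ is Morse--Bott. Then $\kappa$ is constant on each component, and
\[
TV(Y,r)\sim\sum_{M,M'}Z_M(r)\overline{Z_{M'}(r)}\Big(1+\sum_{k\ge1}c_{M,M',k}\,r^{-k}\Big).
\]
\end{theorem}

The rest of the paper proves these two theorems.

\subsection{Poisson summation}

Substitute Theorem \ref{sixj} into Theorem \ref{gauge}. This is legitimate because all the $F_{J,k}$ are supported in one compact subset of $\mL$. We obtain a sum over sign assignments $s$.

Let $d_e$ be the number of tetrahedra at $e$, and $d_e^-$ the number of those with $s=-1$. We have
\[
\prod_f(-1)^{j(f)}=e^{-i\pi\sum d_ej_e},\qquad(-1)^{2j_e}=-e^{i\pi l_e/h},\qquad\theta=\pi-\phi .
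\]
Combining these gives
\[
\prod_e(-1)^{2j_e}\prod_f(-1)^{j(f)}\prod_\tau e^{is(\tau)R(l(\tau))/2h}
=(-1)^{\nE+\nt+\sum2j_ed_e^-}\,e^{iS_s(l)/2h}.
\]

For $l\in\mL$, a coloring is admissible exactly when $2j$ is a cocycle mod $2$. Such vectors form a lattice of index $2^{\nE-\nv+1}/|H^1(Y;\Z/2)|$ in $\Z^{\Edge}$. Its dual lattice consists of the halves of the integer vectors which are boundaries mod $2$. Let $\mathcal M_s$ be the set of $m\in\Z^{\Edge}$ such that $m+d^-$ is a boundary mod $2$. Poisson summation, with $2j_e=l_e/h-1$, gives
\begin{multline}\label{osc}
TV(Y,r)\sim\frac{|H^1(Y;\Z/2)|}{2\,(2\pi^2)^\nv}\Big(\frac r{4\pi^2}\Big)^{(\nE-3\nv)/2}
\sum_s\sum_{m\in\mathcal M_s}(-1)^{\nE+\nt+\sum m_e}\,e^{\frac{i\pi}4\sum s(\tau)}\\
\times\int_\mL e^{\frac{ir}{2\pi}(S_s-2\pi m\cdot l)}\;W\sum_{k\ge0}r^{-k}b_{s,k}\;dl .
\end{multline}
The $b_{s,k}$ are smooth and supported in $\on{supp}\chi$, and $b_{s,0}$ is the left side of \eqref{lead}. The constant in front is the leading term of
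\[
\eta^{2\nv}(h\sin h)^{-\nE}(\pi r^{-3/2})^{\nt}\,2^{\nv-1-\nE}\,|H^1(Y;\Z/2)| .
\]

For large $|m|$, integration by parts bounds each integral by $O((r|m|)^{-n})$ for every $n$. So only finitely many $m$ matter. The critical points of the phase are the flat pairs with $\omega=2\pi m$.

\begin{lemma}\label{lift}
The holonomy of a flat pair with $\omega=2\pi m$ is liftable if and only if $m\in\mathcal M_s$.
\end{lemma}

\begin{proof}
We show that $m+d^-$ is Poincar\'e dual to $w_2$ of the flat $\R^4$-bundle. Order the vertices by distinct real numbers $x_v$, and let $t_v$ be the barycentric coordinates. The sections $\sum_vt_vx_v^kp_v$, $k=0,1,2$, are independent off the $1$-skeleton, by Vandermonde's determinant. So $w_2$ is dual to $\sum n_ee$, where $n_e$ is defined as follows. For $e=ab$, it is the winding number of
\[
\sum_vt_v(x_v-x_a)(x_v-x_b)p_v\ \in\ \R^4/\on{span}(p_a,p_b)
\]
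along a small circle around $e$.

Let $\mathcal D_e$ be the set of $\tau\supset e$ with exactly one vertex strictly between $a$ and $b$. The angle swept out in $\tau$ is $s(\tau)(\phi_{e,\tau}-\pi)$ if $\tau\in\mathcal D_e$, and $s(\tau)\phi_{e,\tau}$ otherwise. Hence
\[
n_e\equiv m_e+\#\{\tau\in\mathcal D_e:s(\tau)=-1\}+\big(1+\tfrac12|\mathcal D_e|\big)\pmod2 .
\]
An ordered tetrahedron belongs to $\mathcal D_e$ for its edges $02$ and $13$, and its other four edges form a boundary. So the second term, as a chain, differs from $d^-$ by a boundary.

The number $\frac12|\mathcal D_e|$ is the Euler characteristic of the subcomplex of the link of $e$ spanned by the vertices between $a$ and $b$. So the third term is the sum, over all simplices of positive dimension, of the edge joining the first vertex to the last. By Goldstein and Turner \cite{GT} this cycle is dual to $w_2(Y)$, which is zero.
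\end{proof}

\subsection{Volumes and Chern--Simons invariants}

At a critical point the phase in \eqref{osc} is $\frac r\pi\sum s(\tau)\Vol(\tau)$. Let $(\alpha,\alpha')$ be a lift of the holonomy. As observed in \cite{TW},
\begin{equation}\label{cs}
\frac1{2\pi^2}\sum_\tau s(\tau)\Vol(\tau)\equiv\pm\big(CS(\alpha)-CS(\alpha')\big)\pmod\Z
\end{equation}
with a universal sign. To see this for any $Y$, regard the developing map as a piecewise smooth isomorphism between the two flat $SU(2)$ bundles. Under it the two connections differ by the pull-back $\varpi$ of a Maurer--Cartan form. Both are flat, so their Chern--Simons invariants differ by $\pm\frac1{24\pi^2}\int_Y\tr\varpi^3$. This is the integral of the pulled-back normalized volume form of $S^3$.

\begin{proof}[Proof of Theorem \ref{all}]
Let $S$ be real analytic on an open subset of $\R^{\nE}$, and let $b$ be smooth with compact support. By \cite{Ma}, $\int e^{irS}b$ has an asymptotic expansion in terms $e^{irc}r^{-k/n}(\log r)^{k'}$ with $k\ge0$ and $0\le k'<\nE$. Here $c$ runs over the critical values of $S$ on the support. The integer $n$ depends only on $S$ and on a compact set containing the support.

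Apply this to each term of \eqref{osc}. There are finitely many relevant phases, and all of them are analytic on $\mL$. Lemma \ref{lift} and \eqref{cs} identify the critical values.
\end{proof}

\subsection{The power of $r$ and the torsion}

Assume the hypothesis of Theorem \ref{witten}. The space $\Hom(\pi_1(Y),SU(2))^2$ covers the liftable part of $\Hom(\pi_1(Y),SO(4))$ with degree $|H^1(Y;\Z/2)|$. So every liftable component $M_0$ is Morse--Bott. The Haar probability measures of $SU(2)^2$ and $SO(4)$ differ by a factor $2$ on the Lie algebra. Hence $\mu\times\mu$ pushes forward to $\frac12|H^1(Y;\Z/2)|\,\mu$.

By the proof of Theorem \ref{value}, the critical sets in \eqref{osc} are manifolds with tangent space $\ker H$. By Theorem \ref{torsion}, $\on{rank}H=\nE-3\nv+h^0-h^1$, where the cohomology has coefficients in $\mathfrak{so}(4)$. Stationary phase contributes $(4\pi^2/r)^{1/2}$ for each normal direction. By \eqref{push} and \eqref{lead}, the component $M_0$ contributes a series in $1/r$ with leading term
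\begin{equation}\label{sp}
\frac{|H^1(Y;\Z/2)|}2\Big(\frac r{4\pi^2}\Big)^{\frac{h^1-h^0}2}e^{\pm2\pi ir(CS(\alpha)-CS(\alpha'))}
\int_{M_0}\int\epsilon\,\frac{\chi(l)}{\bar\chi(\rho)}\,\frac{dp}{(2\pi^2)^\nv}\,d\mu .
\end{equation}
Here $\epsilon$ is the eighth root of unity
\begin{align}
\epsilon&=(-1)^{\nE+\nt+\sum m_e}\,e^{\frac{i\pi}4(\sign H+\sum s(\tau))}\notag\\
&=e^{\frac{i\pi}4\sign H}\prod_\tau\exp\Big(is(\tau)\Big(\frac\pi4+\frac12\sum_{e\subset\tau}\theta_{e,\tau}\Big)\Big).\label{eps}
\end{align}
It is defined for every configuration. It is locally constant on the configurations over $M_0$, since the rank of $H$ is constant there.

Apply this to $S^3$, triangulated as the boundary of a four-simplex $\sigma$. Then $\mu(M_0)=1/(16\pi^4)$ and $h^0=6$, so \eqref{sp} equals $2\pi^2r^{-3}\int\epsilon\chi\,dp\big/\!\int\chi\,dp$. On the other hand, $TV(S^3,r)=\eta^2\sim2\pi^2r^{-3}$. As $|\epsilon|=1$ and $\chi\ge0$ is arbitrary, we conclude that
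\begin{equation}\label{simplex}
\epsilon=1\quad\text{for every configuration on }\partial\sigma .
\end{equation}

\subsection{The Maslov indices}

The next proposition is a precise form of the conjecture on phases made at the end of \cite{TW}. It needs no Morse--Bott hypothesis.

\begin{proposition}\label{maslov}
There is a universal sign such that, for every configuration whose holonomy lifts to $(\alpha,\alpha')$,
\[
\epsilon=\exp\Big(\pm\frac{i\pi}4\big(\kappa(\alpha)-\kappa(\alpha')\big)\Big).
\]
\end{proposition}

\begin{proof}
We allow $Y$ to be disconnected. Suppose first that $(\alpha,\alpha')$ extends over a compact oriented four-manifold $X$ with boundary $Y$. Extend the triangulation so that $Y$ is a full subcomplex. Choose generic $p_v$ at the interior vertices, so that all tetrahedra are non-degenerate.

Apply Theorem \ref{torsion} to the boundary of a four-simplex $\sigma$. It shows that the Hessian $H_{\partial\sigma}$ is a non-degenerate form on the line $E_\sigma=L_\sigma/\delta P_\sigma$. Let $\beta$ be the sum of these forms on $E=\bigoplus E_\sigma$. Let $U\subset E$ be the image of $\R^{\Edge(X)}$, and $U_0\subset U$ the image of the span of the interior edges.

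Each interior tetrahedron occurs in two boundaries $\partial\sigma$, with opposite signs $s$. So the pull-back of $\beta$ to $\R^{\Edge(X)}$ is the Hessian $H$ of $Y$. Therefore $\sign\beta=\sign H+\sign(\beta|_{U^\perp})$. The same cancellation occurs in the product in \eqref{eps}. With \eqref{simplex} this gives
\begin{equation}\label{epsX}
\epsilon=\exp\Big(-\frac{i\pi}4\sign(\beta|_{U^\perp})\Big).
\end{equation}

On $X$ there is an exact sequence
\[
0\to C(Q)\to C(P)\to C(L)\to E\to0,
\]
with $E$ placed in degree $4$. The complexes $C(P)$ and $C(L)$ have homology only in degree $4$, coming from the interior vertices and edges. So the two connecting maps give $E/U_0\cong H_2(Q)$. In the notation of Lemma \ref{bdry}, they send $y=(y_\sigma)$ to $\Xi(y)=\sum_\sigma\xi_{\partial\sigma}(y_\sigma)$. By that lemma, $\partial\Xi(y)=\pm\iota(\sum H_{\partial\sigma}y_\sigma)$, which vanishes exactly when $y\in U^\perp$. Since $C_2(\kk)=0$, we obtain
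\[
\Xi:U^\perp/U_0\cong H_2(X;\g).
\]

Next we identify the form. Given a relative cocycle $\Omega\in Z^2(X,Y;\g)$, write $\Omega|_\sigma=dz_\sigma$ and put $y(\Omega)=(\ell(z_\sigma))\in E$. The maps $\on{ev},\ell$ send the exact sequence
\[
0\to\g\to C^0(\sigma;\g)\to C^1(\sigma;\g)\to Z^2(\sigma;\g)\to0
\]
to $0\to Q_\sigma\to P_\sigma\to L_\sigma\to E_\sigma\to0$, where $E_\sigma=0$ if $\dim\sigma<4$. As in Theorem \ref{torsion}, the two connecting maps of the first sequence send the cycle $\sum\Omega|_\sigma\,\sigma$ to $\pm\Omega\cap[X]$. By naturality, $\Xi(y(\Omega))$ is Poincar\'e dual to $\pm\Omega$. For a second such cocycle $\Omega'$, Lemma \ref{bdry} gives
\[
\langle\Omega',*\,\Xi(y)\rangle=\sum_\sigma\langle z'_\sigma,*\,\partial\xi_{\partial\sigma}(y_\sigma)\rangle=\pm\beta(y(\Omega'),y).
\]
So $\beta$ on $U^\perp/U_0$ is, up to a universal sign, the intersection form of $X$ with coefficients in $(\g,\langle\cdot,*\,\cdot\rangle)$. The star is $+1$ on one $\mathfrak{su}(2)$ factor and $-1$ on the other. By \eqref{aps},
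\[
\sign(\beta|_{U^\perp})=\pm\big(\varrho(\alpha)-\varrho(\alpha')\big).
\]
Both Chern--Simons invariants vanish, since the flat connections extend over $X$. So \eqref{epsX} proves the proposition in this case, and fixes the sign.

In general, the ratio of the two sides is an eighth root of unity. It is multiplicative under disjoint union, and it equals $1$ on boundaries, for any triangulation and any $p$. So it defines a homomorphism to $\Z/8$ from the oriented bordism group
\[
\Omega_3(B(SU(2)^2))=H_3(SU(2)^2;\Z)=H_3(SU(2);\Z)^2 .
\]
Here $SU(2)$ is regarded as a discrete group, and the second equality holds because it is perfect.

It remains to note that $H_3(SU(2);\Z)$ is $2$-divisible. By the work of Dupont, Parry and Sah, it is the kernel of the Dehn invariant $\mathcal P(S^3)/\Z\to\R\otimes\R/\Z$, where $\mathcal P(S^3)$ is the spherical scissors congruence group, and $\mathcal P(S^3)$ is $2$-divisible; see \cite{Du}. The target is torsion-free, so the kernel is $2$-divisible too. Hence the homomorphism is trivial.
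\end{proof}

\begin{proof}[Proof of Theorem \ref{witten}]
By Proposition \ref{maslov}, $\epsilon$ does not depend on $p$. Being locally constant, it is constant on each $M_0$. Fixing $\alpha'$, we see that $\kappa$ is constant on each $M$. The double integral in \eqref{sp} is therefore $\epsilon\,\mu(M_0)=\epsilon\,I(Y,M_0)$.

Pass to pairs $(M,M')$, and exchange $M$ and $M'$ if necessary so that the sign in \eqref{cs} is $+$. We obtain the stated expansion, except that $\kappa$ is replaced by $\varsigma\kappa$ for a universal sign $\varsigma$.

To find $\varsigma$, take $Y=L(3,1)$. There is one non-trivial conjugacy class, and it has $CS=\pm\frac13$ and $\varrho=\pm\frac23$ \cite{Je,APS}. The congruence $\varrho\equiv16\,CS$ forces $(CS,\varrho)=\pm(\frac13,-\frac23)$, so that $(CS,\kappa)=\pm(\frac13,-6)$. Thus the leading coefficient of $e^{2\pi ir/3}$ in our expansion is a positive multiple of $i^\varsigma$.

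On the other hand, put $\zeta=e^{-2\pi i/(3r)}$. The surgery formula and Gauss sum reciprocity give
\[
TV(L(3,1),r)=\Big|\frac1r\sum_{n\bmod2r}\sin^2(nh)\,e^{3ihn^2/2}\Big|^2
=\frac1{6r}\Big|(1-\zeta)+(2+\zeta)e^{-2\pi ir/3}\Big|^2 .
\]
The coefficient of $e^{2\pi ir/3}$ is $(1-\zeta)(2+\bar\zeta)/(6r)\sim i\pi/(3r^2)$. Hence $\varsigma=1$.
\end{proof}

\end{document}
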